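\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\im}{im}
\newcommand{\sub}[1]{\par\medskip\noindent\textbf{#1.}\ }
\newenvironment{stmt}[1]{\par\medskip\noindent\textbf{#1.}\ \itshape}{\par\medskip}

\title{Sharp bounds for the quick estimate of the volume of a polyhedron}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $P\subset\R^n$ be a polytope given by $m$ linear equations in non-negative
variables. Barvinok and Rudelson estimated $\vol P$ by an explicit formula
evaluated at the analytic center of $P$. For all $m$ and $n$, we find the exact
minimum and maximum of the ratio of the volume to this estimate. In particular,
the ratio lies between $e^{-m}$ and $(2\pi m)^{-1/2}$. Equivalently, we determine
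the smallest and the largest central sections of the regular simplex in every
dimension and codimension. We also show that the same formula, evaluated at the
volumetric center, gives $\vol P$ within a factor of $2^{m/2}$.
\end{abstract}

\maketitle

\section{Introduction}

Computing the volume of a polytope given by linear inequalities is $\#$P-hard
\cite{DF88}. Randomized algorithms achieve any prescribed relative error in
polynomial time \cite{D+91}. Deterministic methods lag far behind, and for convex
bodies given by a membership oracle they provably must \cite{BF87}. This makes it
worthwhile to look for explicit formulas that are cheap to evaluate and come with
a guarantee.

We work with polytopes $P=\{x\in\R^n:\ Ax=b,\ x\ge0\}$, where $A$ is an
$m\times n$ matrix. Building on the maximum entropy approach of \cite{BH10},
Barvinok and Rudelson \cite{BR21} proposed an estimate $\E(A,b)$ of $\vol P$ that
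requires only the analytic center of $P$ and two determinants. They proved that
$\vol P/\E(A,b)$ is at most $(1.19)^m$ and, up to a factor subexponential in $m$,
at least $(2\pi e)^{-m/2}\approx(0.24)^m$. For large $m$, this locates the volume
within a factor of $(4.89)^m$.

Here we replace both bounds by the best possible ones, for every pair $m<n$, and
describe the cases of equality. The new bounds differ by a factor of at most
$e^{m-1}/\sqrt m$. Moving the point at which the formula is evaluated reduces the
factor to $2^{m/2}$, and the estimate remains computable in deterministic
polynomial time.

After a rescaling of the coordinates, $P$ becomes a section of a regular simplex
through its centroid, of codimension $m-1$ in the simplex. Such sections have been
studied mostly in the case of hyperplanes, that is, for $m=2$. Webb \cite{We96}
found the largest hyperplane section. Filliman \cite{Fi92} suggested that the
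smallest one is parallel to a facet. Brzezinski \cite{Br13} confirmed this up to a
constant factor, Tang \cite{Ta24} asymptotically, and Ambrus and G\'argy\'an
\cite{AG26} recently proved it. In higher codimension, Dirksen \cite{Di17} obtained
a general upper bound that is not sharp, and the sharp upper bound under an
additional hypothesis on the subspace. To our knowledge, both extremal problems
were open in general codimension. We solve both, without using the hyperplane
results.

\section{The main result and some applications}

\sub{(2.1) The setup}
Let $A$ be an $m\times n$ matrix of rank $m$, where $1\le m<n$, and let
$b\in\R^m$. We assume that
\[
P=\{x\in\R^n:\ Ax=b,\ x\ge 0\}
\]
is bounded and that the set $P^\circ$ of its points with all coordinates positive
is non-empty. Thus $P$ has dimension
\[
d=n-m,
\]
and $\vol P$ is its $d$-dimensional Euclidean volume. For
$x=(\xi_1,\dots,\xi_n)\in P^\circ$, let $X$ be the diagonal matrix with entries
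$\xi_1,\dots,\xi_n$, and let
\[
\E_x=e^n\,\xi_1\cdots\xi_n\,\frac{\sqrt{\det AA^T}}{\sqrt{\det AX^2A^T}} .
\]
The \emph{analytic center} $z$ of $P$ is the point that maximizes
$\sum_j\ln\xi_j$ on $P^\circ$. We consider two estimates,
\[
\E(A,b)=\E_z\qquad\text{and}\qquad \E^*(A,b)=\sup_{x\in P^\circ}\E_x .
\]
The first is the estimate of \cite{BR21}. As for the second, we will see in
Section 3.2 that $-\ln\E_x$ is, up to an additive constant, Vaidya's
\emph{volumetric barrier} of $P$. This function is convex, and its minimum,
attained at the \emph{volumetric center}, can be approximated in deterministic
polynomial time, see \cite{Va96} and \cite{NN94}. Finally, let
\[
\sigma_d=\frac{(d+1)^{d+1/2}}{d!}.
\]

\begin{stmt}{(2.2) Theorem}
Let $P$ be as in Section 2.1.
\begin{enumerate}
\item We have
\[
\vol P\ \le\ \frac{n^{d+1/2}}{e^n\,d!\,\sqrt m}\,\E(A,b)\ \le\
\frac{1}{\sqrt{2\pi m}}\,\E(A,b).
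\]
\item For every $x\in P^\circ$, and in particular for $x=z$, we have
\[
\vol P\ \ge\ \frac{(d+1)^{d+1/2}}{e^n\,d!}\,\E_x\ \ge\ e^{-m}\,\E_x .
\]
\item We have
\[
e^{-m}\,\E^*(A,b)\ \le\ \vol P\ \le\ 2^{m/2}e^{-m}\,\E^*(A,b).
\]
\end{enumerate}
For all $1\le m<n$, the first inequality of Part (1) is an equality for some $P$,
and so is the first inequality of Part (2) with $x=z$.
\end{stmt}

The two sharp bounds have ratio
\[
\frac1{\sqrt m}\Bigl(1+\frac{m-1}{d+1}\Bigr)^{d+1/2}\ \le\ \frac{e^{m-1}}{\sqrt m}.
\]
By (3.4.2) below, $e^d\le\sigma_d\le1.085\,e^d$. Hence the simplified lower bounds
in Parts (2) and (3) lose at most a factor of $1.085$. The upper bound of Part (3)
is optimal within a factor of $2$ whenever $m\le d+2$, see Section 7.4.

Parts (1) and (2) come from two geometric statements. Let $e_1,\dots,e_n$ be the
standard basis of $\R^n$, let $\one=(1,\dots,1)$, and let
\[
\Delta=\{x\in\R^n_+:\ \xi_1+\dots+\xi_n=n\}
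\]
be the regular simplex with vertices $ne_j$ and centroid $\one$.

\begin{stmt}{(2.3) Theorem}
Let $1\le d\le n-1$, and let $H$ be a $d$-dimensional affine subspace of the affine
span of $\Delta$ such that $\one\in H$. Then
\[
\sigma_d\ \le\ \vol(\Delta\cap H)\ \le\ \frac{n^{d+1/2}}{d!\,\sqrt{n-d}} .
\]
Equality holds on the left if and only if $H$ is parallel to a $d$-dimensional face
of $\Delta$. It holds on the right if and only if $H$ contains $d$ vertices of
$\Delta$.
\end{stmt}

For $d=n-2$, we recover the theorems of \cite{AG26} and \cite{We96}. The lower
bound is a special case of the next result, in which no centering is assumed. We
write $v\otimes v$ for the matrix $vv^T$.

\begin{stmt}{(2.4) Theorem}
Let $v_1,\dots,v_n\in\R^d$ satisfy $\sum_jv_j\otimes v_j=I_d$. Then
\[
\vol\{y\in\R^d:\ \langle v_j,y\rangle\le1\ \text{for}\ j=1,\dots,n\}\ \ge\ \sigma_d .
\]
Equality holds if and only if exactly $d+1$ of the vectors are non-zero and their
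sum is $0$.
\end{stmt}

This is a one-sided counterpart of Vaaler's theorem \cite{Va79}, by which the set
defined by $|\langle v_j,y\rangle|\le1$ has volume at least $2^d$.

\sub{(2.5) Example: 2-way transportation polytopes}
For the polytope of non-negative $k\times l$ matrices with prescribed positive row
and column sums, we have $m=k+l-1$. Part (3) gives its volume within a factor of
$2^{(k+l-1)/2}$, whatever the margins are. For the Birkhoff polytope, symmetry and
the concavity of $\ln\E_x$ imply that $\E^*(A,b)=\E(A,b)$. The $m$-th root of
$\vol P/\E(A,b)$ then lies between $1/e\approx0.368$ and $\sqrt2/e\approx0.520$.
By \cite{CM09}, its limit is $1/\sqrt{2\pi}\approx0.399$.

\sub{(2.6) Example: 3-way planar transportation polytopes}
For $r\ge2$, let $P_r$ consist of the non-negative $r\times r\times r$ arrays with
all line sums equal to $1$. Here $n=r^3$, $d=(r-1)^3$ and $m=3r^2-3r+1$. By
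symmetry, both centers have all coordinates equal to $1/r$, so
$\E^*(A,b)=e^nr^{-d}$. Part (3) gives
\[
\Bigl(\frac er\Bigr)^{(r-1)^3}\ \le\ \vol P_r\ \le\
2^{(3r^2-3r+1)/2}\Bigl(\frac er\Bigr)^{(r-1)^3}.
\]

\medskip
Section 3 contains the preliminaries and reduces Parts (1) and (2) to Theorems 2.3
and 2.4. The upper bound of Theorem 2.3 is proved in Section 4. Section 5 contains
the main new inequality, from which we deduce Theorem 2.4 in Section 6. Part (3) is
proved in Section 7.

\section{Preliminaries}

\sub{(3.1) Frames}
For a list $v=(v_1,\dots,v_n)$ of vectors spanning $\R^d$, let
\[
K(v)=\{y:\ \langle v_j,y\rangle\le1\ \text{for all}\ j\}\qquad\text{and}\qquad
D(v)=\Bigl(\det\sum_jv_j\otimes v_j\Bigr)^{1/2}.
\]
The product $D(v)\vol K(v)$ does not change when one invertible linear map is
applied to all the $v_j$. By such a map, we can make $v$ a \emph{frame}, by which
we mean that $\sum_jv_j\otimes v_j=I_d$.

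If $v$ is a frame, the $n\times d$ matrix $V$ with rows $v_j$ has orthonormal
columns. We complete it to an orthogonal matrix $(V\ W)$ and denote the rows of $W$
by $w_1,\dots,w_n\in\R^m$, where $m=n-d$. Then $\sum_jw_j\otimes w_j=I_m$. We write
\[
c_j=\|v_j\|^2,\qquad \ell_j=\|w_j\|^2=1-c_j,\qquad\text{so that}\qquad
\sum_jc_j=d,\quad\sum_j\ell_j=m .
\]
The map $y\mapsto\one-Vy$ is an isometry of $K(v)$ onto $\R^n_+\cap(\one+\im V)$.
If $\ell_j=0$, then $e_j\in\im V$. Hence all $\ell_j$ are positive when $K(v)$ is
bounded. If one vector $v_j$ of a frame is replaced by $tv_j$, the new list $v'$
satisfies
\begin{equation}\tag{3.1.1}
D(v')^2=\ell_j+t^2c_j .
\end{equation}
For a diagonal matrix $X$ with positive diagonal entries, Jacobi's identity for
complementary minors, applied to $(V\ W)^TX(V\ W)$ and its inverse, gives
\begin{equation}\tag{3.1.2}
\det(V^TX^{-1}V)=\frac{\det(W^TXW)}{\det X}.
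\end{equation}

\sub{(3.2) Rescaling the polytope}
For $x\in P^\circ$, let
\[
P_x=X^{-1}P=\R^n_+\cap(\one+\ker AX).
\]
Choose an orthogonal matrix $(V\ W)$ with $\im V=\ker A$. Then $A=CW^T$ for an
invertible matrix $C$. By (3.1.2), the map $X^{-1}$ multiplies volumes in $\ker A$
by
\[
\sqrt{\det V^TX^{-2}V}=\frac{\sqrt{\det W^TX^2W}}{\det X}=\frac{e^n}{\E_x}.
\]
The logarithm of the left hand side is, by definition, the volumetric barrier. We
obtain
\begin{equation}\tag{3.2.1}
\vol P=e^{-n}\,\E_x\,\vol P_x .
\end{equation}
An orthonormal basis of $\ker AX$ identifies $P_x$ with $K(v)$ for a frame $v$, and
the point $\one$ with the origin. Hence Theorem 2.4 implies the first inequality of
Part (2).

For $x=z$, the optimality condition says that $\one$ is orthogonal to $\ker AX$.
Hence $P_z=\Delta\cap H$ for some $H$ as in Theorem 2.3, and that theorem implies
the first inequality of Part (1). Conversely, every section $\Delta\cap H$ is a
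polytope as in Section 2.1, and its analytic center is $\one$ by the inequality of
arithmetic and geometric means. So the equality cases of Theorem 2.3 show that both
bounds are attained.

Lastly, $\Delta\cap H$ is isometric to $K(v)$ for a frame with $\im V=H-\one$. The
equality condition of Theorem 2.4 says that $\im V$ consists of all vectors with
zero sum supported on a fixed set of $d+1$ coordinates. In other words, $H$ is
parallel to a $d$-dimensional face. Thus the lower bound of Theorem 2.3, with its
equality case, follows from Theorem 2.4.

\medskip
Our main tool is the Brascamp--Lieb inequality in Ball's normalization \cite{Ba89}.

\begin{stmt}{(3.3) Lemma}
Let $u_1,\dots,u_n\in\R^k$ be unit vectors, and let $\lambda_1,\dots,\lambda_n>0$
satisfy $\sum_j\lambda_j\,u_j\otimes u_j=I_k$. Then all integrable functions
$f_j:\R\to\R_+$ satisfy
\[
\int_{\R^k}\prod_jf_j(\langle u_j,\omega\rangle)^{\lambda_j}\,d\omega\ \le\
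\prod_j\Bigl(\int_\R f_j\Bigr)^{\lambda_j}.
\]
\end{stmt}

\sub{(3.4) The gamma function}
For $t>0$, define $\varphi(t)$ and $\mu(t)$ by
\[
\varphi(t)=\Gamma(t+1)\,e^t\,t^{-t}=\sqrt{2\pi t}\;e^{\mu(t)} .
\]
The function $\ln\varphi$ is concave, since its second derivative is
$\sum_{i\ge1}(t+i)^{-2}-t^{-1}<0$. Its derivative at $t=1$ is
$\Gamma'(2)=0.4227\dots$. Stirling's series gives the classical bounds
\begin{equation}\tag{3.4.1}
\frac1{12t}-\frac1{360t^3}\ <\ \mu(t)\ <\ \frac1{12t}-\frac1{360t^3}+\frac1{1260t^5}.
\end{equation}
We have $\sigma_0=1$ and $\sigma_d/\sigma_{d-1}=(1+1/d)^{d+1/2}$. Moreover,
\begin{equation}\tag{3.4.2}
\begin{gathered}
1<\Bigl(d+\frac12\Bigr)\ln\Bigl(1+\frac1d\Bigr)<1+\frac1{12d(d+1)},\\
\ln\sigma_d=d+1-\frac{\ln2\pi}2-\mu(d+1),\qquad \mu(d+1)>\frac{0.08}{d+1},
\end{gathered}
\end{equation}
see \cite{Ro55} for the first line. It follows that
$e^d\le\sigma_d\le e^{d+1}/\sqrt{2\pi}$. This gives the second inequality of
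Part (2). It also gives the second inequality of Part (1), because
$t^{d+1/2}e^{-t}$ decreases for $t\ge d+1$.

We will also use the bound
\begin{equation}\tag{3.4.3}
\varphi(t)^2\ \le\ 2\pi(t+0.177)\qquad\text{for}\quad t\ge1 .
\end{equation}
To check it, let $u=1/t\le1$ and $\theta=0.177$. By (3.4.1), we have
$2\mu(t)\le u/6-u^3/252$. Also,
$\ln(1+\theta u)\ge\theta u-\theta^2u^2/2+(\theta^3/3-\theta^4/4)u^3$. Hence
\[
\ln(1+\theta u)-2\mu(t)\ \ge\ u\,(0.0103-0.0157u+0.0055u^2).
\]
The quadratic factor decreases on $[0,1]$ and is positive at $u=1$.

\section{Proof of the upper bound}

We prove the upper bound of Theorem 2.3. The case $m=n-d=1$ is trivial, so let
$m\ge2$. As in \cite{We96} and \cite{Di17}, we integrate an exponential over a
cone. The case $J=\emptyset$ below is Dirksen's theorem \cite{Di17}. To handle the
other cases, we use the freedom in the choice of the exponential.

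\sub{(4.1) More preliminaries}
Let $F$ be the linear span of $H$, so that $\dim F=d+1$ and $\one\in F$. Slicing by
the hyperplanes $\sum_j\xi_j=t$, we get
\[
I:=\int_{F\cap\R^n_+}e^{-\sum_j\xi_j}\,dx
=\vol(\Delta\cap H)\int_0^\infty\Bigl(\frac tn\Bigr)^de^{-t}\,\frac{dt}{\sqrt n}
=\frac{d!}{n^{d+1/2}}\vol(\Delta\cap H).
\]
We have to show that $I\le1/\sqrt m$.

Let $p_j$ be the squared length of the orthogonal projection of $e_j$ onto $F$, and
let $q_j=1-p_j$. Then $0<p_j\le1$, $\sum_jq_j=m-1$, and
\begin{equation}\tag{4.1.1}
|y_j|\le\sqrt{p_j}\,\|y\|\qquad\text{for all}\quad y\in F .
\end{equation}
The positive vectors $\lambda\in\one+F^\perp$ form a bounded set, since their
coordinates sum to $n$. Let $\lambda$ maximize $\sum_jp_j\ln\lambda_j$ on this set,
and put
\[
G=\sum_jp_j\ln\lambda_j\ \ge\ 0\qquad\text{and}\qquad \mathcal H=-\sum_jp_j\ln p_j .
\]
On $F$, we have $\sum_j\xi_j=\sum_j\lambda_j\xi_j$. We apply Lemma 3.3 in $F$ to the
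normalized projections of the $e_j$, with weights $p_j$ and functions
$e^{-\lambda_js/\sqrt{p_j}}$ supported on $s\ge0$. It gives
$I\le\prod_j(\sqrt{p_j}/\lambda_j)^{p_j}$, that is,
\begin{equation}\tag{4.1.2}
-2\ln I\ \ge\ \mathcal H+2G .
\end{equation}

By the optimality of $\lambda$, the vector $(p_j/\lambda_j)$ lies in $F$. It is
therefore orthogonal to $\lambda-\one$, so $\sum_jp_j/\lambda_j=\sum_jp_j$. Define
\[
y_j=1-\frac{p_j}{\lambda_j}\qquad\text{and}\qquad
\delta_j=\frac{p_j}{\lambda_j}-p_j=q_j-y_j .
\]
Then $y\in F$ and $\sum_j\delta_j=0$. Let $t_1,\dots,t_n\in(-1,1)$. We multiply the
inequality $\ln\lambda_j\ge\ln(1-t_j)+1-(1-t_j)/\lambda_j$ by $p_j$ and sum over
$j$. Since $-t-\ln(1-t)\le t^2/(2-2|t|)$, we obtain
\begin{equation}\tag{4.1.3}
2G\ \ge\ 2\sum_jt_j\delta_j-\sum_j\frac{p_jt_j^2}{1-|t_j|}.
\end{equation}

Let $\tau=1/m$ and $J=\{j:\ p_j<\tau\}$. For $j\in J$, write $p_j=\tau(1-\eta_j)$
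with $0<\eta_j<1$, and let
\[
s=\sum_{j\in J}\eta_j,\qquad S=\sum_{j\in J}\eta_j^2 .
\]
We have $q_j>1-\tau$ on $J$ and $\sum_jq_j=m(1-\tau)$, so $|J|\le m-1$. Therefore
\begin{equation}\tag{4.1.4}
s<m-1,\qquad s^2\le(m-1)S,\qquad \sum_{j\notin J}q_j=(m-|J|)(1-\tau)-\tau s .
\end{equation}

\begin{stmt}{(4.2) Lemma}
Let $h(t)=(1+t)\ln(1+t)-t$. Then
\[
\mathcal H\ \ge\ \ln m-\tau h(s)-\tau\sum_{j\in J}h(-\eta_j).
\]
If $J=\emptyset$ and equality holds, then $d$ of the numbers $p_j$ equal $1$.
\end{stmt}

\begin{proof}
Fix $p_j$ for $j\in J$, and let the other $p_j$ vary in $[\tau,1]$ with their sum
fixed. The strictly concave function $\mathcal H$ attains its minimum only at
vertices of this polytope. At a vertex, at most one of the variables differs from
$\tau$ and $1$. By (4.1.4), then $m-|J|-1$ variables equal $\tau$, one equals
$\tau(1+s)$, and the rest equal $1$. Thus exactly $m$ of the numbers
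$p_1,\dots,p_n$ differ from $1$. They have the form $\tau(1+t)$, where $t$ takes the
values $-\eta_j$, $s$ and $0$, and these values sum to $0$. Hence at such a vertex
$\mathcal H=\ln m-\tau\sum h(t)$.
\end{proof}

\begin{stmt}{(4.3) Lemma}
Suppose that $J\ne\emptyset$, and let $\kappa=\dfrac{(1+s)\ln(1+s)}{s(2+s)}$. Then
$\kappa<1/2$ and
\[
2G\ \ge\ \kappa(1+\tau)S-\frac\tau2\sum_{j\in J}\eta_j^2(1-\eta_j).
\]
\end{stmt}

\begin{proof}
Write $1+s=e^{2a}$ with $a>0$. Then $\kappa=a/\sinh2a<1/2$, and
\begin{equation}\tag{4.3.1}
\kappa+\frac{\kappa s}{\sqrt{1+s}}
=\frac{1}{\cosh a}\Bigl(\frac a{2\sinh a}+a\Bigr)
\le\frac{1/2+a}{1+a^2/2}\le1 .
\end{equation}
Let $U=m-|J|+s\ge1+s$, so that $1-\sum_{j\in J}p_j=\tau U$. A prime will denote the
restriction of a vector to the coordinates outside $J$. By (4.1.1), we have
$\|y'\|^2\ge\tau U\|y\|^2$, and hence
\begin{equation}\tag{4.3.2}
y_j\le\sqrt{(1-\eta_j)/U}\;\|y'\|\qquad\text{for}\quad j\in J .
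\end{equation}
Outside $J$ we have $q_j\le1-\tau$. So (4.1.4) gives
$\|q'\|^2\le(1-\tau)^2U-(1-\tau)s$, and therefore
\begin{equation}\tag{4.3.3}
\|q'\|\le(1-\tau)\sqrt U-\frac s{2\sqrt U}.
\end{equation}
We now choose the numbers in (4.1.3). Let
\[
t_j=\kappa\eta_j\quad\text{for}\quad j\in J,\qquad
t_0=\sum_{j\in J}t_j\sqrt{\frac{1-\eta_j}U}\ \le\ \frac{\kappa s}{\sqrt U},\qquad
t'=t_0\frac{\delta'}{\|\delta'\|},
\]
with $t'=0$ if $\delta'=0$. By (4.3.1), we have $1-t_0\ge\kappa$. Using (4.3.2),
then $\|y'\|\le\|q'\|+\|\delta'\|$, and then (4.3.3), we get
\begin{align*}
\sum_{j=1}^nt_j\delta_j
&\ge\sum_{j\in J}t_jq_j-t_0\|y'\|+t_0\|\delta'\|\ \ge\ \sum_{j\in J}t_jq_j-t_0\|q'\|\\
&\ge\sum_{j\in J}t_j\Bigl(q_j-(1-\tau)\sqrt{1-\eta_j}\Bigr)+\frac{t_0s}{2\sqrt U}
\ \ge\ \frac{\kappa(1+\tau)}2S+\frac{t_0s}{2\sqrt U}.
\end{align*}
The last step uses $q_j=1-\tau+\tau\eta_j$ and $\sqrt{1-\eta_j}\le1-\eta_j/2$. On
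the other hand,
\[
\sum_{j\notin J}\frac{p_jt_j^2}{1-|t_j|}\le\frac{t_0^2}{\kappa}\le\frac{t_0s}{\sqrt U}
\qquad\text{and}\qquad
\frac{p_jt_j^2}{1-t_j}\le\frac\tau2\,\eta_j^2(1-\eta_j)\quad\text{for}\quad j\in J .
\]
Substituting these bounds into (4.1.3) completes the proof.
\end{proof}

\sub{(4.4) Proof of the upper bound of Theorem 2.3}
Suppose first that $J\ne\emptyset$. For $0<\eta<1$, we have
\[
h(-\eta)=\sum_{i\ge2}\frac{\eta^i}{i(i-1)}\le\frac{\eta^2(1+\eta)}2 .
\]
Hence Lemmas 4.2 and 4.3 give
\[
\mathcal H+2G-\ln m\ \ge\ \tau\Bigl(\bigl(\kappa(m+1)-1\bigr)S-h(s)\Bigr).
\]
Since $\kappa<1/2$ and $s<m-1$, we have
\[
\frac{\kappa(m+1)-1}{m-1}=\kappa-\frac{1-2\kappa}{m-1}\ >\
\kappa-\frac{1-2\kappa}{s}=\frac{h(s)}{s^2},
\]
where the last equality is the definition of $\kappa$. As $(m-1)S\ge s^2$, we
conclude that $\mathcal H+2G>\ln m$. By (4.1.2), $I<1/\sqrt m$.

If $J=\emptyset$, then $\mathcal H\ge\ln m$ and $G\ge0$, so $I\le1/\sqrt m$. In the
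case of equality, Lemma 4.2 shows that $F$ contains $d$ of the vectors $e_j$, so
$H$ contains $d$ vertices of $\Delta$. Conversely, suppose that
$e_1,\dots,e_d\in F$. Then $F\cap\R^n_+$ is the orthant spanned by these vectors
and the unit vector $(e_{d+1}+\dots+e_n)/\sqrt m$, and $I=1/\sqrt m$. \qed

\section{A general lower bound}

To bound $\vol K(v)$ from below, we construct a probability density on $K(v)$ and
bound it from above. We take the vector of logarithms of $n$ independent standard
exponential random variables, project it onto $\R^d$, and pull the result back to
$K(v)$ by a gradient map. Up to normalization, the map is the gradient of
Guillemin's potential from toric geometry \cite{Gu94}.

\begin{stmt}{(5.1) Theorem}
Let $v$ be a frame such that $K=K(v)$ is bounded. Suppose that real numbers
$\alpha,\beta_1,\dots,\beta_n$ satisfy
\begin{equation}\tag{5.1.1}
\ln\bigl(\sqrt{\ell_j}\,\varphi(t)\bigr)\le\alpha+\beta_jt
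\qquad\text{for all}\quad t>0\quad\text{and}\quad j=1,\dots,n .
\end{equation}
Then
\[
\ln\vol K\ \ge\ n-m\alpha-\sum_j\beta_j .
\]
\end{stmt}

\begin{proof}
For $a\in\R^d$ and $\omega\in\R^m$, let
$s_j=\langle w_j,\omega\rangle-\langle v_j,a\rangle$. The map
$(a,\omega)\mapsto(s_1,\dots,s_n)$ is orthogonal, and $e^{s-e^s}$ is a probability
density on $\R$. Hence
\[
\rho(a)=\int_{\R^m}\prod_j\exp\bigl(s_j-e^{s_j}\bigr)\,d\omega
\]
is a probability density on $\R^d$.

For $y$ in the interior of $K$, let $\xi_j=1-\langle v_j,y\rangle>0$. Define
\[
\theta=\sum_j(1-\beta_j)v_j,\qquad \Phi(y)=\theta-\sum_j(\ln\xi_j)\,v_j,\qquad
M=\sum_j\xi_j\,w_j\otimes w_j .
\]
The map $\Phi$ is the gradient of
$\Psi(y)=\langle\theta,y\rangle+\sum_j(\xi_j\ln\xi_j-\xi_j)$, whose Hessian
$\sum_j\xi_j^{-1}v_j\otimes v_j$ is positive definite. For every $a$, the function
$\Psi(y)-\langle a,y\rangle$ attains its minimum on $K$. It does so in the
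interior, because at a boundary point its derivative towards the origin is
$-\infty$. Hence $\Phi$ is a diffeomorphism of the interior of $K$ onto $\R^d$.
Computing its Jacobian by (3.1.2), we get
\begin{equation}\tag{5.1.2}
1=\int_K\rho(\Phi(y))\,\frac{\det M}{\xi_1\cdots\xi_n}\,dy .
\end{equation}

Fix $y$ and let $a=\Phi(y)$. Since $V^TV=I_d$ and $V^TW=0$, for every $\omega$ we
have
\[
\sum_j(1-\xi_j)s_j=\langle Vy,\,W\omega-Va\rangle=-\langle y,a\rangle
=-\langle\theta,y\rangle+\sum_j(1-\xi_j)\ln\xi_j .
\]
Therefore
\begin{equation}\tag{5.1.3}
\rho(a)=e^{-\langle\theta,y\rangle}\Bigl(\prod_j\xi_j^{1-\xi_j}\Bigr)R,
\qquad\text{where}\quad
R=\int_{\R^m}\prod_j\exp\bigl(\xi_js_j-e^{s_j}\bigr)\,d\omega .
\end{equation}
All $w_j$ are non-zero because $K$ is bounded. Let
\[
t_j=\frac1{\langle M^{-1}w_j,w_j\rangle},\qquad u_j=\sqrt{t_j}\,M^{-1/2}w_j,\qquad
\lambda_j=\frac{\xi_j}{t_j}.
\]
Then the $u_j$ are unit vectors, $\sum_j\lambda_j\,u_j\otimes u_j=I_m$ and
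$\sum_j\lambda_j=m$. After the substitution $\omega\mapsto M^{-1/2}\omega$, we have
$s_j=\langle u_j,\omega\rangle/\sqrt{t_j}-\langle v_j,a\rangle$. The $j$-th factor
in the integrand of $R$ is the $\lambda_j$-th power of
$\exp(t_js_j-e^{s_j}/\lambda_j)$, and
\[
\sqrt{t_j}\int_\R\exp\Bigl(t_js-\frac{e^s}{\lambda_j}\Bigr)\,ds
=\sqrt{t_j}\,\lambda_j^{t_j}\,\Gamma(t_j)
=\xi_j^{t_j}e^{-t_j}\,\frac{\varphi(t_j)}{\sqrt{t_j}} .
\]
Since $\lambda_jt_j=\xi_j$, Lemma 3.3 gives
\begin{equation}\tag{5.1.4}
R\ \le\ \frac1{\sqrt{\det M}}\prod_j\xi_j^{\xi_j}e^{-\xi_j}
\Bigl(\frac{\varphi(t_j)}{\sqrt{t_j}}\Bigr)^{\lambda_j}.
\end{equation}
Next, by Jensen's inequality in an eigenbasis of $M$,
\begin{equation}\tag{5.1.5}
\ln\det M=\sum_j\lambda_j\langle(\ln M)u_j,u_j\rangle
\le\sum_j\lambda_j\ln\langle Mu_j,u_j\rangle=\sum_j\lambda_j\ln(\ell_jt_j).
\end{equation}
By (5.1.3)--(5.1.5) and then (5.1.1), the logarithm of the integrand in (5.1.2) is
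at most
\[
-\langle\theta,y\rangle-\sum_j\xi_j+\sum_j\lambda_j\ln\bigl(\sqrt{\ell_j}\,\varphi(t_j)\bigr)
\ \le\ -\langle\theta,y\rangle+m\alpha+\sum_j(\beta_j-1)\xi_j .
\]
By our choice of $\theta$, the right hand side equals $m\alpha+\sum_j\beta_j-n$ for
every $y$. The result follows from (5.1.2).
\end{proof}

Theorem 5.1 already yields $\vol K\ge e^d$, and hence the bound $e^{-m}$ in
Theorem 2.2. Indeed, $\mu$ is decreasing and $\ln\varphi$ is concave, so with
$\beta=\Gamma'(2)$ we have
\[
\ln\bigl(\sqrt{\ell}\,\varphi(t)\bigr)\le\ln\varphi(\ell t)\le1-\beta+\beta\ell t
\qquad\text{for}\quad 0<\ell\le1 .
\]
For the exact constant $\sigma_d$, we need a different choice of parameters.

\begin{stmt}{(5.2) Corollary}
Let $v$ be a frame such that $K=K(v)$ is bounded and $\ell_j\le0.85$ for all $j$.
Then
\[
\ln\vol K\ \ge\ n-\frac m2\ln2\pi-0.00626\,m-0.08\sum_j\ell_j^2 .
\]
\end{stmt}

\begin{proof}
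For $0<\ell\le0.85$, let
\[
r=0.85+0.16\,\ell,\qquad\beta=\frac{r\ell}2,\qquad
\alpha=\frac{\ln2\pi-1-\ln0.85}2 .
\]
For $t\ge1$, we use (3.4.3) and the inequality $\ln u\le ru-1-\ln r$ to get
\[
2\ln\bigl(\sqrt\ell\,\varphi(t)\bigr)\le\ln2\pi+\ln\bigl(\ell(t+0.177)\bigr)
\le\ln2\pi-1+2\beta t+(0.177\,r\ell-\ln r).
\]
The last bracket is a convex function of $\ell$. At $\ell=0$, it equals $-\ln0.85$.
At $\ell=0.85$ it is smaller, since there $r=1.16\cdot0.85$ and
\[
0.177\,r\ell=0.14834\ldots<0.1484<\ln1.16 .
\]
This proves (5.1.1) for $t\ge1$. Since $\beta<0.42<(\ln\varphi)'(1)$, concavity
gives $\ln\varphi(t)\le\ln\varphi(1)+\beta(t-1)$ for $t<1$. So (5.1.1) holds for
all $t>0$. It remains to apply Theorem 5.1 and to note that
\[
\sum_j\beta_j=0.425\,m+0.08\sum_j\ell_j^2\qquad\text{and}\qquad
0.425-\frac{1+\ln0.85}2<0.00626 .\qedhere
\]
\end{proof}

\section{Proof of Theorem 2.4}

We examine a frame of minimum volume, and show that it satisfies the hypothesis of
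Corollary 5.2. Perturbations of extremal frames were used for sections of the cube
by Ivanov and Tsiutsiurupa \cite{IT21}, and conditions for critical sections of
polytopes go back to Filliman \cite{Fi92}.

\sub{(6.1) More preliminaries: extremal frames}
We proceed by induction on $d$. The case $d=0$ is trivial, with $\sigma_0=1$, so let
$d\ge1$. If a frame has exactly $d+1$ non-zero vectors and their sum is $0$, then
$K(v)$ is isometric to $\{x\in\R^{d+1}_+:\ \sum_j\xi_j=d+1\}$, which has volume
$\sigma_d$. A frame of $d$ vectors gives infinite volume.

Fix $N\ge d+1$. The frames of $N$ vectors form a compact set, and $\vol K(v)$ is
lower semicontinuous on it by Fatou's lemma. Take any minimizing frame, delete its
zero vectors, and denote the result by $v=(v_1,\dots,v_n)$. Let $K=K(v)$. Then
$\vol K\le\sigma_d$. In particular, $K$ is bounded, $m=n-d\ge1$, and $0<c_j<1$ for
all $j$. By Section 3.1,
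\begin{equation}\tag{6.1.1}
D(v')\vol K(v')\ \ge\ \vol K\qquad\text{for every spanning list $v'$ of $n$ vectors.}
\end{equation}
We have to show that $m=1$ and $\sum_jv_j=0$.

Let $K_j$ be the polyhedron defined by all the inequalities except the $j$-th. By
(3.1.1) with $t=0$ and (6.1.1), we have $K_j\ne K$. Hence the $n$ inequalities
define $n$ distinct facets of $K$, and the hyperplane $\langle v_j,y\rangle=1$ meets
the interior of $K_j$. Let
\[
f_j(t)=c_j^{-1/2}\,\vol_{d-1}\{y\in K_j:\ \langle v_j,y\rangle=t\}.
\]
These sections are bounded because $K$ is, and $f_j$ is positive and continuous near
$t=1$. We replace $v_j$ by $v_j/u$ with $u>0$. Then (3.1.1) and (6.1.1) give
\[
\int_{-\infty}^uf_j(t)\,dt\ \ge\ \bigl(\ell_j+c_ju^{-2}\bigr)^{-1/2}\vol K,
\]
with equality at $u=1$. Differentiating at $u=1$, and also letting $u\to\infty$, we
obtain
\begin{equation}\tag{6.1.2}
f_j(1)=c_j\vol K\qquad\text{and}\qquad
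\int_1^\infty f_j(t)\,dt\ \ge\ \bigl(\ell_j^{-1/2}-1\bigr)\vol K .
\end{equation}

\begin{stmt}{(6.2) Lemma}
We have $\sum_jc_jv_j=0$, and $c_j\le\dfrac d{d+1}$ for all $j$.
\end{stmt}

\begin{proof}
By (6.1.2), the $j$-th facet of $K$ has volume $c_j^{3/2}\vol K$. Its outer unit
normal is $v_j/\sqrt{c_j}$. The outer unit normals of a polytope, weighted by the
volumes of the facets, sum to zero. This gives the first claim.

Thus the vector $(c_1,\dots,c_n)$ is orthogonal to the columns of $V$. Bessel's
inequality for $e_j$ then gives $c_j+c_j^2/\sum_ic_i^2\le1$. If $c_j$ is the largest
of the numbers, then $\sum_ic_i^2\le d\,c_j$, and hence $c_j+c_j/d\le1$.
\end{proof}

\begin{stmt}{(6.3) Lemma}
If $d\ge2$, then $c_j>0.15\,\dfrac{d+1}d$ for all $j$.
\end{stmt}

\begin{proof}
We drop the index $j$ from $c_j$, $\ell_j$ and $f_j$. The projections of
$v_1,\dots,v_n$ onto $v_j^\perp$ form a frame there, and its polyhedron is
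$K\cap v_j^\perp$. By the induction hypothesis, $f(0)\ge\sigma_{d-1}/\sqrt c$. By
(6.1.2), $f(1)\le c\,\sigma_d$. Hence
\begin{equation}\tag{6.3.1}
\frac{f(0)}{f(1)}\ \ge\ c^{-3/2}\Bigl(1+\frac1d\Bigr)^{-d-1/2}.
\end{equation}
Write $f(0)/f(1)=(1+\epsilon/d)^{d-1}$ with $\epsilon>-d$. By the Brunn--Minkowski
inequality, $f^{1/(d-1)}$ is concave on its support. If $\epsilon>0$, it follows
that
\[
f(t)\le f(1)\max\Bigl\{0,\ 1-\frac{\epsilon(t-1)}d\Bigr\}^{d-1}
\quad\text{for}\quad t\ge1,
\qquad\text{so}\qquad \int_1^\infty f(t)\,dt\le\frac{f(1)}\epsilon .
\]
Comparing this with (6.1.2), we see that, whatever the sign of $\epsilon$,
\begin{equation}\tag{6.3.2}
\epsilon\ \le\ \frac c{\ell^{-1/2}-1}=\ell+\sqrt\ell\ \le\ 2-\frac32c .
\end{equation}
Write $c=\gamma(1+1/d)$, and suppose that $\gamma\le0.15$. Let $a=2-3\gamma/2$, so
that $a\ge1.775$ and $\epsilon\le a$. From (6.3.1) and (3.4.2), we get
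\begin{align*}
-\frac32\ln\gamma
&\le(d+2)\ln\Bigl(1+\frac1d\Bigr)+(d-1)\ln\Bigl(1+\frac ad\Bigr)\\
&\le(2d+1)\ln\Bigl(1+\frac1d\Bigr)+\frac{(d-1)(a-1)}{d+1}\\
&\le1+a+\frac1{6d(d+1)}-\frac{2(a-1)}{d+1}\ \le\ 3-\frac32\gamma .
\end{align*}
Hence $\gamma-\ln\gamma\le2$. But $\gamma-\ln\gamma$ decreases on $(0,1)$ and equals
$2.047\dots$ at $\gamma=0.15$, a contradiction.
\end{proof}

\sub{(6.4) Proof of Theorem 2.4}
Suppose that $m\ge2$. Then $K$ has at least $d+2$ facets, so $d\ge2$. By Lemmas 6.2
and 6.3, every $c_j$ lies between $c_-=0.15(d+1)/d$ and $c_+=d/(d+1)$. In
particular, $\ell_j\le0.85$. Summing the inequalities $(c_j-c_-)(c_+-c_j)\ge0$, we
obtain
\[
\sum_jc_j^2\ \le\ (c_-+c_+)\,d-0.15\,n=\frac{d^2}{d+1}-0.15\,(m-1),
\]
and therefore
\[
\sum_j\ell_j^2=m-d+\sum_jc_j^2\ \le\ 0.85\,(m-1)+\frac1{d+1}.
\]
Now we apply Corollary 5.2 and (3.4.2). Since $m\le2(m-1)$ and
$1-\frac12\ln2\pi>0.08106$, we get
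\begin{align*}
\ln\vol K-\ln\sigma_d
&\ge(m-1)\Bigl(1-\frac{\ln2\pi}2\Bigr)+\mu(d+1)-0.00626\,m-0.08\sum_j\ell_j^2\\
&\ge(m-1)(0.08106-0.01252-0.068)\ >\ 0 .
\end{align*}
This contradicts $\vol K\le\sigma_d$, so $m=1$.

The $d+1$ numbers $c_j$ sum to $d$, and none exceeds $d/(d+1)$, so they are all
equal. Lemma 6.2 now gives $\sum_jv_j=0$, and hence $\vol K=\sigma_d$. Since the
minimizing frame was arbitrary, this proves both the inequality and the description
of equality. \qed

\section{Proof of Part (3)}

The lower bound of Part (3) follows from Part (2). For the upper bound, we follow
the scheme of Ball's proof of the bound $2^{m/2}$ for sections of the cube
\cite{Ba89}, which is also the scheme of Section 4 of \cite{BR21}. The difference is
that the rates of our exponential random variables depend on the frame.

\begin{stmt}{(7.1) Lemma}
For $0<\ell\le1/2$ and $c=1-\ell$, we have
\[
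\frac{c^{-c/\ell}}{2\pi}\int_\R(1+\ell s^2)^{-1/(2\ell)}\,ds\ \le\ \sqrt2 .
\]
\end{stmt}

\begin{proof}
In terms of $p=1/\ell\ge2$, the left hand side is
\[
\Bigl(\frac p{p-1}\Bigr)^{p-1}
\frac{\sqrt p\;\Gamma\bigl(\frac{p-1}2\bigr)}{2\sqrt\pi\;\Gamma\bigl(\frac p2\bigr)},
\]
which equals $\sqrt2$ at $p=2$. With $\psi=\Gamma'/\Gamma$, its logarithmic
derivative is
\[
\ln\frac p{p-1}-\frac1{2p}-\frac{\psi\bigl(\frac p2\bigr)-\psi\bigl(\frac{p-1}2\bigr)}2
=\int_0^\infty e^{-(p-1)t}
\Bigl(\frac{1-e^{-t}}t-\frac{e^{-t}}2-\frac1{1+e^{-t}}\Bigr)dt .
\]
The integrand is negative, since $(1-e^{-t})/t\le(1+e^{-t})/2$ and
$1/(1+e^{-t})>1/2$.
\end{proof}

\begin{stmt}{(7.2) Theorem}
Let $v$ be a list of $d+m$ vectors spanning $\R^d$, where $m\ge0$. Then
\[
D(v)\,\inf_{\theta\in\R^d}\int_{K(v)}e^{\langle\theta,y\rangle}\,dy\ \le\ 2^{m/2}e^d .
\]
\end{stmt}

\begin{proof}
The left hand side is invariant under invertible linear maps, so we may assume that
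$v$ is a frame. We use induction on $m$. If $m=0$, the $v_j$ are orthonormal, and
the integral equals $e^d$ for $\theta=\sum_jv_j$.

Let $m\ge1$. If $\ell_j\ge1/2$ for some $j$, we delete $v_j$. The polyhedron can only
grow, and by (3.1.1) the new value of $D$ is at least $1/\sqrt2$. So the bound
follows from the induction hypothesis.

Suppose now that all $\ell_j<1/2$. Let $Z_j$ be independent random variables with
densities $c_je^{-c_j\xi}$ on $\xi>0$, and let $Y=\sum_jZ_jw_j$. A density $p_Y$ of
$Y$ is obtained by integrating the joint density of the $Z_j$ over the fibers of
$W^T$. This version of $p_Y$ is lower semicontinuous by Fatou's lemma, so an upper
bound that holds almost everywhere holds everywhere. For $\theta=\sum_jc_jv_j$, we
have $\langle\theta,y\rangle=d-\sum_jc_j(1-\langle v_j,y\rangle)$, and hence
\[
\int_{K(v)}e^{\langle\theta,y\rangle}\,dy=\frac{e^d}{c_1\cdots c_n}\;p_Y(W^T\one).
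\]
By Fourier inversion, Lemma 3.3 with weights $\ell_j$, and Lemma 7.1,
\begin{align*}
p_Y(W^T\one)
&\le\frac1{(2\pi)^m}\int_{\R^m}\prod_j
\Bigl(1+\frac{\langle w_j,\omega\rangle^2}{c_j^2}\Bigr)^{-1/2}d\omega\\
&\le\prod_{j:\ \ell_j>0}
\Bigl(\frac{c_j}{2\pi}\int_\R(1+\ell_js^2)^{-1/(2\ell_j)}\,ds\Bigr)^{\ell_j}
\ \le\ \prod_jc_j^{\ell_j+c_j}\,2^{\ell_j/2}=2^{m/2}c_1\cdots c_n .\qedhere
\end{align*}
\end{proof}

\sub{(7.3) Proof of Part (3)}
Let $x$ be the centroid of $P$, and identify $P_x$ with $K(v)$ as in Section 3.2.
Then the origin is the centroid of $K(v)$. By Jensen's inequality, the integral in
Theorem 7.2 is at least $\vol K(v)$ for every $\theta$. Hence
$\vol P_x\le2^{m/2}e^d$, and (3.2.1) gives
\[
\vol P\ \le\ 2^{m/2}e^{-m}\,\E_x\ \le\ 2^{m/2}e^{-m}\,\E^*(A,b). \tag*{\qed}
\]

\sub{(7.4) Example: a simplex with doubled facets}
Let $m\le d+2$, and let $P$ be defined by the equations
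\[
\xi_1+\dots+\xi_{d+1}=d+1\qquad\text{and}\qquad
\xi_{d+1+i}=\xi_i\quad\text{for}\quad i=1,\dots,m-1 .
\]
Put $a_i=2$ for $i<m$ and $a_i=1$ for $m\le i\le d+1$, so that $\sum_ia_i=n$. For
$x\in P^\circ$, the polytope $P_x$ is a linear image of a regular simplex of volume
$\sigma_d$. By (3.1.2), the square of the Jacobian of this linear map is
\[
\Bigl(\prod_{i=1}^{d+1}\frac{a_i}{\xi_i^2}\Bigr)\,
\frac1{d+1}\sum_{i=1}^{d+1}\frac{\xi_i^2}{a_i}
\ \ge\ 2^{m-1}\,\frac{d+1}n\ \ge\ 2^{m-2}.
\]
Here we used $\xi_1\cdots\xi_{d+1}\le1$ and the Cauchy--Schwarz inequality. Since
$\sigma_d\ge e^d$, formula (3.2.1) gives
\[
\vol P\ \ge\ \tfrac12\,2^{m/2}e^{-m}\,\E^*(A,b).
\]
Thus the constant $\sqrt2$ in Part (3) cannot be lowered.

\end{document}
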